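\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}

\title{Galois Groups of Arithmetic Fourier Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L$-functions obtained by twisting a pure perverse sheaf on a connected commutative algebraic group over a large finite field by characters of large order. If the support of the sheaf is a Sidon set of sufficiently high order, we prove that almost all of these $L$-functions have alternating or symmetric Galois group over the cyclotomic field, and that their splitting fields are largely independent. This is an analogue of Chavdarov's theorem for families which are not parametrized by a variety. It applies to Dirichlet $L$-functions over $\mathbb{F}_q[t]$, to twists of elliptic curves, and to class group characters, and it yields the linear independence of their zeros. The proof uses no reduction modulo primes. It combines Tannakian fiber functors with a positivity theorem for small cyclotomic integers.
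\end{abstract}
\maketitle

\section{Introduction}

There are two basic questions about a family of $L$-functions over a large finite field. The first asks how the zeros are distributed on the circle. The second asks what the zeros are as algebraic numbers: what is their Galois group, and which multiplicative relations do they satisfy? For families parametrized by a variety, the first is answered by Deligne's theorem. The second is the subject of work of Chavdarov \cite{Chav} and Kowalski \cite{Ko1,Ko2}; see also \cite{Jou,CFJ}.

For families indexed by the characters of a connected commutative algebraic group $G$, the first question is answered by Katz \cite{Ka1,Ka2}, Forey--Fres\'an--Kowalski \cite{FFK}, and Zurbuchen \cite{Z}. To our knowledge, the second has been treated only for unipotent groups, whose characters do form a variety. Perret-Gentil \cite{PG} proves generic linear independence for Dirichlet characters modulo $t^d$, and leaves squarefree moduli open because no such variety exists for them.

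The known method reduces the $L$-function modulo auxiliary primes and applies the Chebotarev theorem. Both steps break down for a torus or an abelian variety. No Chebotarev theorem is available for the characters, and the degree of the coefficient field $\BQ(\chi)$ grows with the finite field. In this article we develop a different method. Its simplest consequence is the following.

\begin{theorem*}
Let $d\geq 35$ and let $q$ be a prime power which is large in terms of $d$. Let $\fm\in\mathbb{F}_q[t]$ be irreducible of degree $d$. For every Dirichlet character $\chi$ modulo $\fm$ of order at least $q^{d-1/4}$, the Galois group of $L(\chi,T)$ over $\BQ(\chi)$ is $A_{d-1}$ or $S_{d-1}$.
\end{theorem*}

Almost all characters have such an order, and $q$ is allowed to be prime. Write the inverse roots of $L(\chi,T)$ as $q^{1/2}e^{2\pi i\vartheta_{\chi,n}}$. The sum of the angles $\vartheta_{\chi,n}$ is governed by a Gauss sum, so we omit one of them.

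\begin{theorem*}
In the same situation, there is a set $\mathcal{X}$ of $\gg_d q^{d-3}$ characters modulo $\fm$ such that $1$ and the angles $\vartheta_{\chi,n}$, for $\chi\in\mathcal{X}$ and $1\leq n\leq d-2$, are linearly independent over $\BQ$.
\end{theorem*}

Linear independence of this kind is the standard hypothesis in the study of Chebyshev's bias \cite{Cha}. For comparison, the sieve in \cite{PG} reaches sets of $o(\log q)$ characters modulo $t^d$, in fixed characteristic.

\subsection{Statements}
Let $G$ be a connected commutative algebraic group over a field $k$ with $q$ elements. Put $\Gamma=G(k)$ and let $N$ be the exponent of $\Gamma$. Let $M$ be a geometrically irreducible perverse sheaf on $G$, pure of weight $w$, whose local factors have coefficients in the integers of a number field $E$. Its support $Z$ has dimension $e\geq1$. At an unramified character $\chi$ of $\Gamma$, the $L$-function
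\[
L(\chi,T)=\det(1-T\,\Fr\mid H^0_c(G,M_\chi))
\]
is a polynomial over $E_N:=E(\mu_N)$. Its degree $r$ is the Tannakian dimension of $M$.

The variety $Z$ is called \emph{$h$-Sidon} if a sum of $h$ points of $Z(\overline{k})$ determines its summands up to order. This notion is used in \cite{FFK} to compute Tannakian groups. We choose integers $m\geq1$, $\kappa\geq0$, and $K$ such that
\begin{equation}\label{hyp}
eK\geq mw+\kappa,\qquad Z\text{ is }(4K+2)\text{-Sidon},\qquad r\geq 4K+2.
\end{equation}
A character $\chi$ is \emph{admissible} if its conjugates over $E$ are unramified and $|\ker\chi|\leq q^{\kappa+1/4}$. The constants below depend only on $E$ and on a bound for the complexity of $(G,M)$. In particular, they do not depend on the characteristic.

\subsubsection{Galois groups} The main result is Theorem \ref{THM_Galois}.

\begin{theorem*}
For all but $O(|\Gamma|/q)$ admissible characters $\chi$, the polynomial $L(\chi,T)$ is irreducible over $E_N$, and its Galois group is transitive on the sets of $n$ roots for every $n\leq m$. If $m\geq4$ and $r\geq34$, this Galois group contains $A_r$.
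\end{theorem*}

\subsubsection{Independence} The next statement is Theorem \ref{THM_Indep}.

\begin{theorem*}
Suppose $m\geq4$, $r\geq34$, and $Z$ is $h$-Sidon with $h\geq4K+2$. After removing $O(|\Gamma|q^{-1/(5h)})$ admissible characters, each field is the splitting field of $L(\chi,T)$ over $E_N$ for only
\[
O\big(|\Gamma|\,q^{\kappa+1-e(h-2)}\big)
\]
of the remaining ones. If $t$ of the remaining characters have distinct splitting fields, then the joint Galois group contains $A_r^t$, and the angles of the zeros, with one omitted for each character, are linearly independent together with $1$.
\end{theorem*}

Section \ref{SEC_Examples} applies these theorems to composite moduli, to twists of elliptic curves, and to the Jacobians of all curves of gonality at least $19$.

\subsubsection{Limitations} We do not decide between $A_r$ and $S_r$. The theorems say nothing when $\Gamma$ has small exponent, for example for a modulus which splits into linear factors. The constants come from a compactness argument and are not explicit. The classification of finite simple groups enters through \cite{GT} and through the list of $4$-transitive groups.

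\subsection{Method}
Let $\Theta_\chi$ be the unitary Frobenius class of $\chi$. If the Galois group of $L(\chi,T)$ is too small, then some non-symmetric polynomial of low degree in the roots is an algebraic integer $\beta\in E_N$. We study the measure which gives the class $\Theta_{\sigma\chi}$ the weight $|\sigma\beta|^2$, where $\sigma$ runs through $\mathrm{Gal}(E_N/E)$.

\subsubsection{Supports} By an argument of Cassels and Loxton \cite{Cas,Lox}, the number $\beta$ is a combination of few roots of unity. Hence the weight has a sparse Fourier transform. On the other hand, a large representation of the Tannakian group corresponds to a perverse sheaf with large support. The two are therefore almost orthogonal. It follows that the limiting measure has a density $\Phi$ which is a polynomial of low degree in $\tr\Theta,\ldots,\tr\Theta^K$ and their conjugates. For this step we need a single set of characters which gives fiber functors for all representations at once. Such a set is provided by \cite{Z}.

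\subsubsection{Positivity} A density is non-negative at the traces of unitary matrices. The central result, Theorem \ref{THM_Density}, says that $\Phi$ is non-negative on \emph{all} of $\BC^K$. To prove it, we lift a sparse function to the free abelian group on the closed points of $Z$. There the traces become Gaussian variables, which are unbounded.

\subsubsection{Colliding eigenvalues} Suppose, for example, that one inverse root $\alpha_1$ lies in $E_N$, and put $\beta=r\alpha_1-\sum\alpha_i$. The normalized weight has size $\varepsilon^2$ at suitable matrices at distance $\varepsilon$ from the identity. The traces of their powers are within $O(\varepsilon^2)$ of the traces of the identity. A non-negative polynomial which vanishes at the identity is then $O(\varepsilon^4)$, a contradiction.

Loxton's theorem has been applied to irreducibility over cyclotomic fields by Dvornicich and Zannier \cite{DZ}, and to cyclotomic Weil numbers by Kedlaya (see \cite{SZ}). In those applications the number of roots of unity is bounded, while here it is a power of $q$. Multiple transitivity is used to reach the alternating group in \cite{BV}, for random polynomials. The passage from Galois groups to linear independence is the method of Girstmair, as used in \cite{Ko2}.

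\medskip
\begin{center}\textbf{Notations and Conventions}\end{center}
\begin{itemize}
\item We identify $\overline{\BQ}_\ell$ with $\BC$ and regard $E$ as a subfield. Purity refers to all complex conjugates of the Frobenius eigenvalues. The extension of $k$ of degree $n$ is $k_n$.
\item We put $Q=q^e$ and $H=\mathrm{Gal}(E_N/E)\subseteq(\BZ/N)^\times$. The automorphism attached to $j\in H$ is $\sigma_j$, and $\avg_j$ is the average over $H$.
\item For $t\colon\Gamma\to\BC$ we put $\hat t(\chi)=\sum_x t(x)\chi(x)$. The mean square of $\hat t$ over $\widehat\Gamma$ is $\|t\|_2^2$. All $\ell^p$-norms use the counting measure.
\item The \emph{size} of an irreducible representation of $\mathrm{PGL}_r$ is $\sum|\lambda_i|$, where $\lambda\in\BZ^r$ is its highest weight. Since $\sum\lambda_i=0$, the size is even.
\item Implied constants may depend on $E$, on the complexity bound, and on any representation, polynomial, or integer which is held fixed.
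\end{itemize}

\section{Preliminaries}

\subsection{Fiber functors} We use the Tannakian category $\langle M\rangle$ generated by a perverse sheaf under convolution, and the closed sets of characters, as defined in \cite{Z}.

\begin{theorem}[{\cite[Prop.~3.15, Thm.~3.31, \S7]{Z}}]\label{THM_Z}
Let $M$ be geometrically irreducible and pure of weight zero, with Tannakian dimension $r>0$. Let $\Delta$ be a closed set of characters.
\begin{enumerate}
\item The sheaf $M$ is $\Delta$-unramified if and only if, for $\chi\notin\Delta$, the map $H^*_c(G,M_\chi)\to H^*(G,M_\chi)$ is an isomorphism and these groups are concentrated in degree zero, of dimension independent of $\chi$.
\item In that case every object of $\langle M\rangle$ is $\Delta$-unramified and pure of weight zero, and $H^0_c(G,(-)_\chi)$ is a fiber functor for each $\chi\notin\Delta$. The tensor product of two objects is a subquotient of ${}^pH^0$ of their $!$-convolution.
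\item The sheaf $M$ is unramified outside a closed set which contains a proportion $o(1)$ of the characters of $G(k_n)$ as $n\to\infty$. The Frobenius classes of the other characters equidistribute, in Ces\`aro mean over $n$, in a maximal compact subgroup of the arithmetic Tannakian group.
\end{enumerate}
\end{theorem}

\subsection{Complexity} We say $(G,M)$ has \emph{complexity at most $c$} if $G$ has a locally closed embedding into a projective space of dimension at most $c$ for which the embedding, the addition, the inversion, and $M$ have complexity at most $c$ in the sense of \cite{QST}, and if $r\leq c$. We need three facts from \cite[\S\S6--7]{QST}.
\begin{enumerate}
\item The six operations and the passage to perverse Jordan--H\"older factors preserve bounded complexity.
\item A complex of bounded complexity has stalks of bounded dimension. It is lisse along a partition into boundedly many subvarieties of bounded degree.
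\item The trace function $t$ over $k_n$ of a geometrically irreducible perverse sheaf of weight zero and bounded complexity satisfies $\|t\|_2^2=1+O(q^{-n/2})$.
\end{enumerate}

\begin{lemma}\label{LEM_Stalks}
Let $M'$ be an irreducible perverse sheaf of bounded complexity, pure of weight zero, with support of dimension $d'\geq1$. The sheaf $\mathcal{H}^{-i}(M')$ has weights $\leq-i$ and vanishes unless $1\leq i\leq d'$. It is non-zero at $O(q^{ni})$ points of $G(k_n)$, and at $O(q^{n(i-1)})$ points if $i<d'$.
\end{lemma}
\begin{proof}
Combine the support conditions for an intermediate extension with fact (2).
\end{proof}

\subsection{Standing hypotheses} Until the end of Section \ref{SEC_Galois}, the sheaf $M$ is as in the introduction, it is $\Delta$-unramified for a given closed set $\Delta$, the pair $(G,M)$ has complexity at most $c$, and \eqref{hyp} holds. The condition on the local factors means that
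\[
\det(1-T\,\Fr_P\mid M):=\prod_i\det(1-T\,\Fr_P\mid\mathcal{H}^i(M))^{(-1)^i}\in\mathcal{O}_E[[T]]
\]
for all closed points $P$. At a general point of $Z$ this forces $w\geq e$. Hence $m\leq K<r$, and the integers $r,e,w,m,\kappa,K$ are bounded in terms of $c$.

We write $\chi(P)$ for the value of $\chi$ on the sum of the geometric points of $P$. The trace formula gives
\[
L(\chi,T)=\prod_P\det(1-\chi(P)T^{\deg P}\Fr_P\mid M).
\]
A character is admissible if $\chi^j\notin\Delta$ for all $j\in H$ and $|\ker\chi|\leq q^{\kappa+1/4}$. For such a character $\sigma_jL(\chi,T)=L(\chi^j,T)$. The inverse roots $\alpha_i$ are algebraic integers whose conjugates all have absolute value $q^{w/2}$. The class $\Theta_\chi$ in $\mathrm{U}(r)$ has the eigenvalues $\alpha_i/q^{w/2}$. We put $M^\circ=M(w/2)$.

\subsection{Cycles} A \emph{cycle} is a finite sum $D=\sum n_PP$ of closed points of $Z$ with $n_P\in\BZ$. Its \emph{degree} is $\sum n_P\deg P$ and its \emph{size} is $\|D\|=\sum|n_P|\deg P$. Each cycle has a sum in $\Gamma$, so $\chi(D)$ is defined. The Sidon condition in \eqref{hyp} implies:
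\begin{equation}\label{inj}
\text{distinct cycles of degree zero and size}\leq4K+2\text{ have distinct sums.}
\end{equation}

\begin{lemma}\label{LEM_Count}
Fix $n$ and $l$. There are $O(Q^n)$ cycles of size $n$. For every cycle $D$,
\[
\sum_{\substack{D_1+\cdots+D_l=D\\ \|D_i\|\leq n}}Q^{-(\|D_1\|+\cdots+\|D_l\|)/2}\ll Q^{-\|D\|/2}.
\]
\end{lemma}
\begin{proof}
The first claim follows from $|Z(k_i)|\ll Q^i$. For the second, induction reduces us to $l=2$. Write $D_1=D'+D''$, where $D'$ is supported on the support of $D$ and $D''$ is disjoint from it. There are $O(1)$ choices for $D'$, and $\|D_1\|+\|D_2\|\geq\|D\|+2\|D''\|$. Finally $\sum_{D''}Q^{-\|D''\|}\ll1$.
\end{proof}

\subsection{The Gaussian model} We consider polynomials in $x_1,\overline{x}_1,x_2,\overline{x}_2,\ldots$, where $x_n$ and $\overline{x}_n$ have degree $n$. A polynomial is \emph{balanced} if it is invariant under the rotations $x_n\mapsto u^nx_n$ with $|u|=1$. Let $\CP_s$ be the space of balanced polynomials of degree $\leq2s$. They involve only $x_1,\ldots,x_s$. Let $\gamma$ be the law of independent centered complex Gaussians with $\int|x_n|^2d\gamma=n$. Orthogonality of polynomials refers to $\gamma$. A balanced polynomial orthogonal to $\CP_s$ is orthogonal to all polynomials of degree $\leq2s$. For a unitary matrix $\Theta$ we write $\Psi(\Theta)=\Psi(\tr\Theta,\tr\Theta^2,\ldots)$.

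\begin{lemma}\label{LEM_Isometry}
If $2s\leq r$, the map $\Psi\mapsto\Psi(\Theta)$ is an isometry from $\CP_s$ onto the span of the characters of $\mathrm{PU}(r)$ of size $\leq2s$.
\end{lemma}
\begin{proof}
By a theorem of Diaconis and Shahshahani \cite[Thm.~2.1]{DE}, the Haar moments of the traces agree with the moments of $\gamma$ if the holomorphic and antiholomorphic degrees are at most $r$. So the map is an isometry. Its image lies in the span of the constituents of $\mathrm{std}^{\otimes a}\otimes(\mathrm{std}^\vee)^{\otimes a}$ for $a\leq s$, and these have size $\leq2s$. Both spaces have a basis indexed by the pairs of partitions of a common integer $a\leq s$.
\end{proof}

Let $X_P$ be independent uniform variables on the unit circle, indexed by the closed points of $Z$, and put $X^D=\prod X_P^{n_P}$. Let $a_P$ be $(-1)^e$ times the trace of $\Fr_P$ on $\mathcal{H}^{-e}(M^\circ)$, so that $a_P\ll Q^{-\deg P/2}$. We define
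\[
\mathbf{x}_n=\sum_{\deg P=n}n\,a_PX_P,\qquad
\mathbf{p}_n=\sum_{l\deg P=n}\deg P\cdot\Tr(\Fr_P^l\mid M^\circ)\,X_P^l.
\]
We write $\mathbf{x}(\chi)$ and $\mathbf{p}(\chi)$ for the values at $X_P=\chi(P)$. For $\chi\notin\Delta$ we have $\mathbf{p}_n(\chi)=\tr\Theta_\chi^n$.

\begin{lemma}\label{LEM_Model}
Fix a polynomial $\Psi$ and expand $\Psi(\mathbf{x})=\sum_D\Psi_DX^D$.
\begin{enumerate}
\item We have $\BE\,\Psi(\mathbf{x})=\int\Psi\,d\gamma+O(q^{-1/2})$.
\item We have $\Psi_D\ll Q^{-\|D\|/2}$. If $\Psi$ is orthogonal to all polynomials of degree $\leq\|D\|$, then $\Psi_D\ll q^{-1/2}Q^{-\|D\|/2}$.
\item If $\Psi\in\CP_{2K+1}$, the function $\Psi(\mathbf{p}(\chi))-\Psi(\mathbf{x}(\chi))$ has mean square $O(1/q)$ over $\widehat\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fact (3) and Lemma \ref{LEM_Stalks} give $\BE|\mathbf{x}_n|^2=n+O(q^{-1/2})$. The variables $\mathbf{x}_n$ are independent and rotation invariant, and their higher cumulants are $O(1/q)$. This proves (1). The same estimate holds if boundedly many points $P$ are omitted.

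(2) We may assume $\|D\|\leq\deg\Psi$. Write $\mathbf{x}=\mathbf{x}'+\mathbf{x}''$, where $\mathbf{x}''$ collects the points in the support of $D$. Expand $\Psi$ in a Taylor series in $\mathbf{x}''$ and $\overline{\mathbf{x}}''$, and average over $\mathbf{x}'$. A Taylor monomial of degree $n$ has coefficients $O(Q^{-n/2})$, and it contains $X^D$ only if $n\geq\|D\|$. This gives the first bound. A monomial of degree $\|D\|$ is multiplied by $\BE\,\partial\Psi(\mathbf{x}')=\int\partial\Psi\,d\gamma+O(q^{-1/2})$, for the corresponding derivative $\partial$. By integration by parts, the integral is the pairing of $\Psi$ with a polynomial of degree $\leq\|D\|$. This gives the second bound.

(3) By Lemma \ref{LEM_Stalks}, the squared absolute values of the coefficients of $\mathbf{p}_n-\mathbf{x}_n$ sum to $O(1/q)$. The inequalities of Khintchine and H\"older give $\BE|\Psi(\mathbf{p})-\Psi(\mathbf{x})|^2\ll1/q$. Only cycles of degree zero and size $\leq4K+2$ occur in this difference. By \eqref{inj}, its mean square over $\widehat\Gamma$ is the same.
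\end{proof}

\section{Supports}
Here we show that large representations of the Tannakian group give sheaves with large support. We then single out the characters to which the rest of the argument applies.

\subsection{The Tannakian group} The first step is the moment argument of \cite[Ch.~8]{FFK}.

\begin{proposition}\label{PROP_Big}
The arithmetic Tannakian group of $M^\circ$ contains $\mathrm{SL}_r$.
\end{proposition}
\begin{proof}
The group is reductive because $M$ is irreducible. Let $t$ be the trace function of $M^\circ$ over $k_n$. As $Z$ is $4$-Sidon, the mean of $|\hat t|^8$ is at most $24\|t\|_2^8=24+o(1)$. By Theorem \ref{THM_Z}(3), the eighth absolute moment of the trace on a maximal compact subgroup is at most $24$. A reductive subgroup of $\mathrm{GL}_r$ with this property contains $\mathrm{SL}_r$ if $r\geq5$, by \cite[Thm.~1.4]{GT}.
\end{proof}

Let $V$ be an irreducible representation of $\mathrm{PGL}_r$. It is cut out of a mixed tensor power of the standard representation by permutations and contractions. The same construction gives an object $M_V$ of $\langle M^\circ\rangle$. By Proposition \ref{PROP_Big}, this is an irreducible perverse sheaf. It is pure of weight zero, and its complexity is bounded in terms of $c$ and $V$. By Theorem \ref{THM_Z}(2), its trace function $t_V$ satisfies
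\begin{equation}\label{fiber}
\hat t_V(\chi)=\tr V(\Theta_\chi)\qquad\text{for all }\chi\notin\Delta.
\end{equation}

\subsection{Large representations}

\begin{theorem}\label{THM_Support}
If $V$ has size $>2K$, the support of $M_V$ has dimension at least $e(2K+1)$. Consequently $t_V=t_V'+t_V''$ with
\[
\|t_V'\|_\infty\ll Q^{-K-1/2},\qquad\|t_V''\|_2^2\ll1/q.
\]
\end{theorem}
\begin{proof}
Put $s=2K+1$. By Lemma \ref{LEM_End}, the representation $V\otimes V^\vee$ has a constituent $U$ of size $2s$. The support of $M_U$ lies in the closure of $\operatorname{supp}M_V-\operatorname{supp}M_V$. So for the first claim it suffices to prove $\dim\operatorname{supp}M_U\geq2se$.

For this we replace $k$ by $k_n$ and let $n\to\infty$. By Lemma \ref{LEM_Isometry}, we have $\tr U(\Theta)=\Psi(\Theta)$ for a unit vector $\Psi\in\CP_s$ orthogonal to $\CP_{s-1}$. Using \eqref{inj}, let $W$ be the function on $\Gamma$ with value $\Psi_D$ at the sum of $D$, and zero elsewhere. Then $\widehat W(\chi)=\Psi(\mathbf{x}(\chi))$ and $\|W\|_2^2=1+o(1)$.

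On the unramified characters of Theorem \ref{THM_Z}(3), the functions $\widehat W$ and $\hat t_U$ differ by $o(1)$ in mean square, by Lemma \ref{LEM_Model}(3). The mean square of $\hat t_U$ on these characters tends to $1$ in Ces\`aro mean, by Proposition \ref{PROP_Big}. Hence the other characters contribute $o(1)$ to the mean square of $\widehat W$, in Ces\`aro mean. Since $\|t_U\|_2\ll1$, we conclude that $\langle t_U,W\rangle\to1$ in Ces\`aro mean.

Suppose $\dim\operatorname{supp}M_U<2se$. Then $\|t_U\|_1\ll Q^sq^{-1/2}$. By Lemma \ref{LEM_Model}(2), the cycles of size $2s$ contribute a function of sup norm $O(Q^{-s})$ to $W$. The smaller cycles contribute a function of $\ell^2$-norm $O(q^{-1/2})$. Thus $\langle t_U,W\rangle\to0$, a contradiction.

For the second claim, we return to $k$. Let $t_V'$ be the contribution of the sheaves $\mathcal{H}^{-i}(M_V)$ with $i\geq es$, and apply Lemma \ref{LEM_Stalks}.
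\end{proof}

\subsection{Good sequences} Consider the functions $\hat t_V''$ for $V$ of size $>2K$, and the functions $\Psi(\mathbf{p}(\chi))-\Psi(\mathbf{x}(\chi))$ for the monomials $\Psi\in\CP_K$. We list them as $\eta_1,\eta_2,\ldots$, in an order which depends only on $r$ and $K$. The mean square of $\eta_i$ is at most $C_i/q$, where $C_i>0$ depends only on $i$ and $c$. We put
\[
\mathcal{E}(\chi)=\sum_{i\geq1}2^{-i}C_i^{-1}\avg_j|\eta_i(\chi^j)|^2.
\]
The mean of $\mathcal{E}$ over $\widehat\Gamma$ is at most $1/q$.

\begin{definition}
A sequence of tuples $(k,G,M,\Delta,\chi)$ is \emph{good} if the standing hypotheses hold with fixed $c,E,r,e,w,m,\kappa,K$, the characters $\chi$ are admissible, $q\to\infty$, and $\mathcal{E}(\chi)\to0$.
\end{definition}

Along a good sequence we have $\avg_j|\eta_i(\chi^j)|^2\to0$ for each $i$.

\begin{lemma}\label{LEM_Compact}
Suppose there is no good sequence all of whose terms violate a given property. Then the property holds for all but $O(|\Gamma|/q)$ admissible characters.
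\end{lemma}
\begin{proof}
The numerical invariants take finitely many values. Hence there is $\delta>0$ such that the property holds whenever $q\geq1/\delta$ and $\mathcal{E}(\chi)\leq\delta$. At most $|\Gamma|/(\delta q)$ characters have $\mathcal{E}(\chi)>\delta$.
\end{proof}

\section{Positivity}
This section is devoted to the following theorem.

\begin{theorem}\label{THM_Density}
Along a good sequence, let $\beta\in E_N$ be algebraic integers whose conjugates over $\BQ$ are all $O(B)$, where $1\leq B\leq q^{mw/2}$. Put $f(j)=\sigma_j(\beta)/B$. Let $\nu$ be a weak limit of the measures
\[
\avg_j|f(j)|^2\,\delta_{\Theta_{\chi^j}}
\]
on the conjugacy classes of $\mathrm{PU}(r)$.
\begin{enumerate}
\item There is $\Phi\in\CP_K$ with $\nu=\Phi(\Theta)\,d\Theta$, where $d\Theta$ is the Haar measure.
\item The polynomial $\Phi$ is non-negative on $\BC^K$.
\item If $\beta=B=1$, then $\Phi=1$.
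\end{enumerate}
\end{theorem}

Part (3) says that the Galois conjugates of a single $L$-function equidistribute.

\subsection{Lifting sparse functions} Let $\chi\in\widehat\Gamma$ and $a\colon\mu_N\to\BC$. An \emph{edge} is a pair $(\zeta,D)$, where $\zeta\in\mu_N$ and $D$ is a cycle of degree zero and size $\leq2K$. It leads from $\zeta$ to $\zeta'=\zeta\chi(D)$, and its \emph{mass} is
\[
|a(\zeta)a(\zeta')|\,Q^{-\|D\|/2}.
\]
For a sparse function $a$, the labels $D$ are almost the gradient of a potential.

\begin{proposition}\label{PROP_Lift}
Suppose $\|a\|_2\ll1$ and $|\ker\chi|\cdot\|a\|_1^2\ll Q^Kq^{1/2}$. The total mass of the edges is $O(1)$. There is a map $s$ from $\mu_N$ to the group of cycles such that the edges with
\[
s(\zeta')-s(\zeta)\neq D
\]
have total mass $o(1)$ as $q\to\infty$.
\end{proposition}

The potential is obtained by rounding the mean displacement of a random walk. This is a finite-time version of the corrector of Kipnis and Varadhan \cite{KV}.

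\begin{proof}
We may assume $a\geq0$. By \eqref{inj}, each value of $\chi$ is taken by at most $|\ker\chi|$ cycles of degree zero and size $\leq4K$. These sizes are even, so
\begin{equation}\label{long}
\sum_{\substack{\deg D=0\\2K<\|D\|\leq4K}}Q^{-\|D\|/2}\sum_\zeta a(\zeta)a(\zeta\chi(D))\leq Q^{-K-1}|\ker\chi|\cdot\|a\|_1^2\ll q^{-1/2}.
\end{equation}
Define a symmetric operator by $(\mathcal{A}a)(\zeta)=\sum_DQ^{-\|D\|/2}a(\zeta\chi(D))$, with the sum over the edges at $\zeta$. The total mass is $\mu=\langle\mathcal{A}a,a\rangle$. Lemma \ref{LEM_Count} and \eqref{long} give
\[
\mu^2\leq\|a\|_2^2\,\langle\mathcal{A}^2a,a\rangle\ll\mu+q^{-1/2}.
\]
Hence $\mu\ll1$.

\emph{The walk.} We walk on the support of $a$. At each step, with probability $1/2$ we stay in place and record the label $0$. Otherwise we follow an outgoing edge with probability proportional to its mass. The starting point is weighted by the measure $a\cdot\mathcal{A}a$, of total mass $\mu$, and $\int$ denotes the resulting integral over paths. The walk is stationary and reversible, where reversing a step changes the sign of its label. Its transition operator $\Pi$ is self-adjoint, and it is positive semidefinite because of the idle steps.

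Let $S_n$ be the sum of the first $n$ labels. The edge with $D=0$ shows $\mathcal{A}a\geq a$. So a path $\zeta_0,\ldots,\zeta_l$ with labels $D_1,\ldots,D_l$, after its idle steps are deleted, has weight at most
\[
a(\zeta_0)a(\zeta_l)\prod_iQ^{-\|D_i\|/2}.
\]
At the first time when $\|S_l\|>2K$, we have $\|S_l\|\leq4K$. By Lemma \ref{LEM_Count} and \eqref{long}, the paths for which this happens by time $n$ have measure $O_n(q^{-1/2})$. Therefore
\begin{equation}\label{confined}
\int\|S_n\|^2\leq4K^2\mu+O_n(q^{-1/2}).
\end{equation}

\emph{A real potential.} We view cycles as vectors with one real coordinate for each closed point, and write $|\cdot|$ for the Euclidean norm. Put $v_n=\int|S_n|^2$. Let $g_n(\zeta)$ be the expectation of $S_n$ for the walk started at $\zeta$, so that $g_n=\sum_{i<n}\Pi^ig_1$. Splitting off the first step and reversing it gives
\[
v_{n+1}-v_n=v_1-2\sum_{i<n}\langle g_1,\Pi^ig_1\rangle.
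\]
These differences are non-increasing and $v_0=0$. Hence
\[
v_{2n+1}-v_{2n}\leq\frac{v_{2n+1}}{2n+1}.
\]
Let $\tau$ be the integral over $\zeta$ of the variance of $S_n$ for the walk started at $\zeta$. Given the middle point of a path of length $2n$, its two halves are independent walks started there. Thus $v_{2n}=2\tau$. Conditioning on the middle step $(\zeta,D)$ of a path of length $2n+1$ gives in the same way
\[
v_{2n+1}=2\tau+\int|\epsilon|^2,\qquad\text{where }\epsilon=D+g_n(\zeta')-g_n(\zeta).
\]
If $q$ is large in terms of $n$, then \eqref{confined} yields
\[
\int|\epsilon|^2\ll\frac1n,\qquad\int\sum_P|g_n(\zeta)_P|\leq\int\|S_n\|\ll1,
\]
with constants independent of $n$.

\emph{Rounding.} Choose $u$ uniformly in $[1/4,3/4]$ and put $s(\zeta)_P=\lfloor u-g_n(\zeta)_P\rfloor$. For a given edge, the equation $s(\zeta')_P-s(\zeta)_P=D_P$ fails with probability at most $2|\epsilon_P|$. It never fails if $D_P=0$ and both $|g_n(\zeta)_P|$ and $|g_n(\zeta')_P|$ are less than $1/4$. The number $R$ of the remaining points $P$ satisfies $\int R\ll1$. By Cauchy--Schwarz, the expected mass of the failing edges is
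\[
\ll\int R^{1/2}|\epsilon|\ll n^{-1/2}.
\]
Some value of $u$ achieves this bound. Since $n$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The density}

\begin{proof}[Proof of Theorem \ref{THM_Density}]
For $\zeta,\xi\in\mu_N$ we define
\[
a(\zeta)=(N|H|)^{-1/2}\sum_{j\in H}f(j)\zeta^{-j},\qquad
\rho(\xi)=\sum_\zeta a(\zeta)\overline{a(\zeta\xi)}=\avg_j|f(j)|^2\xi^j.
\]
We have $\|a\|_2^2=\rho(1)\ll1$. The sum defining $a(\zeta)$ equals $\Tr_{E_N/E}(\beta\zeta^{-1})/B$, and $|H|\gg\varphi(N)$. Lemma \ref{LEM_Loxton} therefore gives $\|a\|_1\ll4^{\omega(N)}B\ll q^{1/16}B$, because $N\leq|\Gamma|\leq q^{O(1)}$. By \eqref{hyp},
\begin{equation}\label{sparse}
|\ker\chi|\cdot\|a\|_1^2\ll q^{\kappa+mw+3/8}\leq Q^Kq^{3/8}.
\end{equation}

(1) Let $V$ have size $>2K$. Theorem \ref{THM_Support} and \eqref{sparse} give
\[
\avg_j|f(j)|^2\,\hat t_V'(\chi^j)=\sum_{x\in\Gamma}t_V'(x)\rho(\chi(x))\ll Q^{-K-1/2}|\ker\chi|\cdot\|a\|_1^2\ll q^{-1/8}.
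\]
The contribution of $t_V''$ tends to zero because the sequence is good and $f$ is bounded. By \eqref{fiber}, we obtain $\int\tr V\,d\nu=0$. The Peter--Weyl theorem and Lemma \ref{LEM_Isometry} now give a real polynomial $\Phi\in\CP_K$ with $\nu=\Phi(\Theta)\,d\Theta$.

(2) Let $s$ be the potential from Proposition \ref{PROP_Lift}. For $z\in\mu_N$ and a balanced polynomial $\Psi$ on $\BC^K$, of any degree, we put
\[
R_z=\sum_{\zeta\,:\ \zeta=z\chi(s(\zeta))}a(\zeta)X^{s(\zeta)},\qquad
\Lambda(\Psi)=\sum_z\BE\big(|R_z|^2\,\Psi(\mathbf{x})\big).
\]
If $\Psi\geq0$ on $\BC^K$, then $\Lambda(\Psi)\geq0$. Expanding the square gives
\begin{equation}\label{Lambda}
\Lambda(\Psi)=\sum_{\deg D=0}\Psi_D\sum_{\zeta\,:\ s(\zeta\chi(D))-s(\zeta)=D}a(\zeta)\overline{a(\zeta\chi(D))}.
\end{equation}
We claim that for each fixed $\Psi$
\begin{equation}\label{limit}
\Lambda(\Psi)\longrightarrow\int\Phi\Psi\,d\gamma.
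\end{equation}

Suppose first $\Psi\in\CP_K$. By Proposition \ref{PROP_Lift} and Lemma \ref{LEM_Model}(2), dropping the condition on $s$ in \eqref{Lambda} costs $o(1)$. Hence
\[
\Lambda(\Psi)=\sum_D\Psi_D\,\rho(\chi(D))+o(1)=\avg_j|f(j)|^2\,\Psi(\mathbf{x}(\chi^j))+o(1).
\]
As the sequence is good, we can replace $\mathbf{x}$ by $\mathbf{p}$. The limit is then $\int\Phi(\Theta)\Psi(\Theta)\,d\Theta$, which equals $\int\Phi\Psi\,d\gamma$ by Lemma \ref{LEM_Isometry}.

Suppose next that $\Psi$ is orthogonal to $\CP_K$. In \eqref{Lambda}, the two points $\zeta$ and $\zeta\chi(D)$ determine $D$. So the terms with $\|D\|>2K$ contribute $O(Q^{-K-1}\|a\|_1^2)=o(1)$. By Lemma \ref{LEM_Model}(2), the other terms contribute $O(q^{-1/2})$ times the total mass of the edges. Thus $\Lambda(\Psi)\to0=\int\Phi\Psi\,d\gamma$. This proves \eqref{limit}.

Let $\psi$ be any polynomial on $\BC^K$ in the variables and their conjugates. We apply \eqref{limit} to the average of $|\psi|^2$ under the rotations $x_n\mapsto u^nx_n$, which preserve $\Phi$ and $\gamma$. This gives $\int\Phi|\psi|^2d\gamma\geq0$. Polynomials are dense in $L^2((1+|\Phi|)\gamma)$, since this measure has exponential moments. Hence $\Phi\geq0$ on $\BC^K$.

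(3) Here $\|a\|_2=1$ and $\|a\|_1\ll q^{1/16}$. Formula \eqref{Lambda} gives $\Lambda(\Psi)=\Psi_0+O(Q^{-1}\|a\|_1^2)$, which tends to $\int\Psi\,d\gamma$. Comparison with \eqref{limit} shows $\Phi=1$.
\end{proof}

\section{Galois groups}\label{SEC_Galois}
We now compare the order of vanishing of a density with the order of vanishing of the weight which defines it.

\subsection{Multiple transitivity} For $1\leq n<r$ and real $\varepsilon$, we put
\[
\Theta_{n,\varepsilon}=\operatorname{diag}\big(\underbrace{-1,\ldots,-1}_{n-1},\ e^{i(r-n)\varepsilon},\ \underbrace{e^{-i\varepsilon},\ldots,e^{-i\varepsilon}}_{r-n}\big).
\]

\begin{lemma}\label{LEM_Collision}
Let $\Phi$ be a non-negative polynomial on $\BC^K$ with $\Phi(\Theta_{n,0})=0$. Then $\Phi(\Theta_{n,\varepsilon})=O(\varepsilon^4)$.
\end{lemma}
\begin{proof}
We have $\tr\Theta_{n,\varepsilon}^l=\tr\Theta_{n,0}^l+O(\varepsilon^2)$ for each $l$. The gradient of $\Phi$ vanishes at a zero of $\Phi$.
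\end{proof}

\begin{theorem}\label{THM_Galois}
For all but $O(|\Gamma|/q)$ admissible characters $\chi$, the polynomial $L(\chi,T)$ is irreducible over $E_N$, and its Galois group is transitive on the sets of $n$ roots for every $n\leq m$. If $m\geq4$ and $r\geq34$, this Galois group contains $A_r$.
\end{theorem}
\begin{proof}
By factoring $L(\chi,T)$ into irreducible polynomials, we let its Galois group act on $\{1,\ldots,r\}$ so that $\sigma\alpha_i=\alpha_{\sigma i}$. This is possible even if there are repeated roots. Transitivity of this action means irreducibility.

We use Lemma \ref{LEM_Compact}. Suppose the first assertion fails along a good sequence. Let $n\leq m$ be minimal such that the action on $n$-element subsets is not transitive, and let $\Omega$ be one of its orbits. After passing to a subsequence, $n$ and $\Omega$ are constant. Consider
\[
F(y_1,\ldots,y_r)=\sum_{|S|=n}c_S\prod_{i\in S}y_i,\qquad c_S=\binom rn1_\Omega(S)-|\Omega|.
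\]
The integers $c_S$ are non-zero and Galois invariant, and their sum is zero. Let $|S_0|<n$. By the minimality of $n$, the sum $\sum_{S\supseteq S_0}c_S$ depends only on $|S_0|$. Summing over all $S_0$ of that cardinality shows that it vanishes. Hence $F$ is unchanged when a common constant is added to all variables. In particular,
\begin{equation}\label{design}
F(y)=c_S\prod_{i\in S}(y_i-u)\qquad\text{if }|S|=n\text{ and }y_i=u\text{ for all }i\notin S.
\end{equation}

The algebraic integer $\beta=F(\alpha_1,\ldots,\alpha_r)$ lies in $E_N$. We apply Theorem \ref{THM_Density} with $B=q^{nw/2}$ and obtain, along a subsequence, a polynomial $\Phi$. The number $f(j)$ is the value of $F$ at some ordering of the eigenvalues of $\Theta_{\chi^j}$. Let $F_-(\Theta)$ and $F_+(\Theta)$ be the minimum and the maximum of $|F|^2$ over all orderings of the eigenvalues of $\Theta$. These are continuous class functions on $\mathrm{PU}(r)$. By Theorem \ref{THM_Density}(3), the inequalities $F_-\leq|f|^2\leq F_+$ pass to the limit, and continuity gives
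\[
F_-(\Theta)\leq\Phi(\Theta)\leq F_+(\Theta)\qquad\text{for all }\Theta.
\]
By \eqref{design}, we have $F_+(\Theta_{n,0})=0$ and $F_-(\Theta_{n,\varepsilon})\gg\varepsilon^2$ for small $\varepsilon$. This contradicts Lemma \ref{LEM_Collision}.

A group of degree $r\geq34$ which is transitive on $4$-element subsets is $4$-transitive, by \cite{Kan}. A $4$-transitive group of degree $r\geq25$ contains $A_r$, by the classification of finite simple groups \cite{Cam}.
\end{proof}

\begin{corollary}\label{COR_Every}
If $q$ is large in terms of $c$ and $E$, the conclusion of Theorem \ref{THM_Galois} holds for every admissible character with $|\ker\chi|\leq q^{1/4}$.
\end{corollary}
\begin{proof}
The set of exceptions is stable under $H$. The orbit of such a character has $\gg|\Gamma|q^{-1/2}$ elements.
\end{proof}

\subsection{Independence} We write the inverse roots of $L(\chi,T)$ as $q^{w/2}e^{2\pi i\vartheta_{\chi,n}}$ for $1\leq n\leq r$.

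\begin{theorem}\label{THM_Indep}
Suppose $m\geq4$, $r\geq34$, and $Z$ is $h$-Sidon with $h\geq4K+2$. There is a set $\mathcal{Y}$, consisting of all but $O(|\Gamma|q^{-1/(5h)})$ admissible characters, with the following properties.
\begin{enumerate}
\item A given field is the splitting field of $L(\chi,T)$ over $E_N$ for at most $O(|\Gamma|q^{\kappa+1}Q^{2-h})$ characters $\chi\in\mathcal{Y}$.
\item If $\chi_1,\ldots,\chi_t\in\mathcal{Y}$ have distinct splitting fields, the Galois group of $\prod_lL(\chi_l,T)$ over $E_N$ contains $A_r^t$.
\item In that case, $1$ and the angles $\vartheta_{\chi_l,n}$, for $l\leq t$ and $n\leq r-1$, are linearly independent over $\BQ$.
\end{enumerate}
\end{theorem}
\begin{proof}
Note that $h\leq\dim G$ is bounded. We first remove the exceptions to Theorem \ref{THM_Galois}.

For two remaining characters, let $\mathcal{G}\subseteq S_r\times S_r$ be the joint Galois group. By Goursat's lemma, its commutator subgroup is either $A_r\times A_r$ or, after renumbering the roots, the diagonal copy of $A_r$. In the second case $\mathcal{G}$ lies in the diagonal copy of $S_r$, which is the normalizer. So the second case occurs exactly when the splitting fields agree. A subgroup of $A_r^t$ which surjects onto each pair of factors is the whole group \cite[Lem.~5.2.2]{Rib}. This proves (2).

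For (3), consider the integer vectors $(b_{l,n})$ with $\sum b_{l,n}\vartheta_{\chi_l,n}\in\BQ$, where $n$ runs up to $r$. They form a saturated subgroup which is stable under the Galois group. Suppose one of them is not constant in $n$, for some $l$. Applying $\sigma-1$ for a suitable $\sigma$ in the $l$-th factor $A_r$ gives a non-zero vector of sum zero supported in the $l$-th block. Since $A_r$ acts irreducibly on the vectors of sum zero, all ratios of roots of $L(\chi_l,T)$ are roots of unity. These ratios are fixed by the perfect group $A_r$. An element of $A_r$ which fixes one root would then fix all of them, which is absurd. So every relation is constant in $n$, and (3) follows.

It remains to prove (1). We may assume that an admissible character exists, so that $|\Gamma|/N\leq q^{\kappa+1/4}$. We write
\[
|\mathbf{x}_1(\chi)|^2=\sum_{P\in Z(k)}|a_P|^2+u_0(\chi)+u_1(\chi).
\]
Here $u_0$ collects the terms $a_P\overline{a}_{P'}\chi(P-P')$ with $P\neq P'$ for which $P-P'\in\Gamma$ has order at most $Q^hq^{-\kappa-1/2}$, and $u_1$ collects the other terms with $P\neq P'$.

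Let $b\leq Q^hq^{-\kappa-1/2}$ divide $N$. The subgroup $\Gamma[b]$ has at most $b|\Gamma|/N\leq Q^hq^{-1/4}$ elements. If one of its cosets contains $y$ points of $Z(k)$, the Sidon condition gives $y^h/h!\leq|\Gamma[b]|$, so $y\ll Qq^{-1/(4h)}$. Summing over the divisors $b$ shows that $u_0$ has mean square $O(q^{-1/(5h)})$ over $\widehat\Gamma$.

We claim there is $\delta>0$ with the following property. Suppose $q\geq1/\delta$, the characters $\chi$ and $\chi'$ have the same splitting field, and $\mathcal{E}(\chi)$, $\mathcal{E}(\chi')$, $\avg_j|u_0(\chi'^j)|^2$ are at most $\delta$. Then some monomial $\Psi\in\CP_K$ satisfies
\begin{equation}\label{correlation}
\Big|\avg_j\Psi(\Theta_{\chi^j})\,u_1(\chi'^j)\Big|\geq\delta.
\end{equation}

Suppose not, and take counterexamples with $\delta\to0$. After passing to a subsequence, both $\chi$ and $\chi'$ form good sequences. We have $|\tr\Theta_{\chi'^j}|^2=1+u_1(\chi'^j)+o(1)$ in mean square over $j$. Apply Theorem \ref{THM_Density} to $\chi$ and the integer $\sum\alpha_i'$, where the $\alpha_i'$ are the inverse roots of $L(\chi',T)$. The resulting density lies in $\CP_K$. By the failure of \eqref{correlation}, it has the same pairings with $\CP_K$ as the constant $1$. Hence
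\begin{equation}\label{uncorrelated}
\avg_j|\tr\Theta_{\chi'^j}|^2\,\delta_{\Theta_{\chi^j}}\longrightarrow d\Theta.
\end{equation}
Number the roots so that the joint Galois group is diagonal. Then
\[
\beta=r\sum_i\alpha_i\alpha_i'-\sum_i\alpha_i\sum_i\alpha_i'
\]
lies in $E_N$. Let $\Phi$ be the polynomial given by Theorem \ref{THM_Density} for $\chi$, $\beta$, and $B=q^w$, along a subsequence. With suitable orderings $\theta_i$ and $\theta_i'$ of the eigenvalues of $\Theta=\Theta_{\chi^j}$ and $\Theta'=\Theta_{\chi'^j}$, we have
\[
f(j)=\sum_i(r\theta_i-\tr\Theta)\theta_i'=\sum_i\theta_i(r\theta_i'-\tr\Theta').
\]
The first expression shows $\Phi(\Theta_{1,0})=0$. If $\Theta$ is a scalar multiple of $\Theta_{1,\varepsilon}$, the second gives, for some $i$,
\[
|f(j)|^2=|e^{ir\varepsilon}-1|^2\,|r\theta_i'-\tr\Theta'|^2\geq|e^{ir\varepsilon}-1|^2\big(r^2/2-|\tr\Theta'|^2\big).
\]
This inequality holds up to an arbitrarily small error near the class of $\Theta_{1,\varepsilon}$, uniformly in $\Theta'$. By \eqref{uncorrelated} and Theorem \ref{THM_Density}(3), we get $\Phi(\Theta_{1,\varepsilon})\geq|e^{ir\varepsilon}-1|^2(r^2/2-1)$. This contradicts Lemma \ref{LEM_Collision} and proves the claim.

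We may assume $q\geq1/\delta$. We define $\mathcal{Y}$ by also removing the characters with $\mathcal{E}(\chi)>\delta$ or $\avg_j|u_0(\chi^j)|^2>\delta$. Fix $\chi\in\mathcal{Y}$ and $\Psi$. Each element $x=P-P'$ which occurs in $u_1$ has an orbit $Hx$ with $\gg Q^hq^{-\kappa-1}$ elements. By orthogonality, the function
\[
\chi'\longmapsto\avg_j\Psi(\Theta_{\chi^j})\,\chi'(jx)
\]
has mean square $O(1/|Hx|)$ over $\widehat\Gamma$. The absolute values of the coefficients of $u_1$ sum to $O(Q)$. So the left side of \eqref{correlation} has mean square $O(Q^{2-h}q^{\kappa+1})$ as a function of $\chi'$. Markov's inequality proves (1).
\end{proof}

\section{Examples}\label{SEC_Examples}
We apply the results with $E=\BQ$, $e=1$, and $m=4$. The complexity bounds come from \cite[\S\S6--7]{QST}: varieties and morphisms cut out by boundedly many equations of bounded degree have bounded complexity, and so do sheaves of bounded rank and conductor on a line.

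\begin{lemma}\label{LEM_Kernel}
If $|\Gamma|/N\leq q^{\kappa+1/8}$, then all but $O(|\Gamma|q^{-1/9})$ characters satisfy $|\ker\chi|\leq q^{\kappa+1/4}$.
\end{lemma}
\begin{proof}
Any other character has order $N/b$ for a divisor $b>q^{1/8}$ of $N$. The characters killed by $N/b$ form a subgroup of index at least $b$. Now use the divisor bound.
\end{proof}

\subsection{Dirichlet characters} Let $\fm\in k[t]$ have degree $d$. Let $G$ be the unit group of the algebra $k[t]/\fm$, viewed as an algebraic group. Let $Z\subset G$ be the closed curve of elements $t-x$ with $\fm(x)\neq0$. It is $d$-Sidon, because two monic polynomials of degree $d$ which are congruent modulo $\fm$ are equal.

\begin{theorem}\label{THM_Dirichlet}
Let $d\geq\max(35,19+4\kappa)$. Suppose $\Gamma=(k[t]/\fm)^\times$ has exponent at least $|\Gamma|q^{-\kappa-1/8}$. This holds, for example, if $\fm$ has an irreducible factor of degree at least $d-\kappa$.
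\begin{enumerate}
\item For all but $O_d(q^{d-1/9})$ characters $\chi$ modulo $\fm$, the Dirichlet $L$-function has degree $d-1$, and its Galois group over $\BQ(\mu_N)$ contains $A_{d-1}$.
\item If $q$ is large in terms of $d$, there is a set of $\gg_dq^{d-\kappa-3}$ characters which satisfies (2) and (3) of Theorem \ref{THM_Indep}.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $M=\overline{\BQ}_\ell[1]$ on $Z$, so that $w=1$ and $L(\chi,T)$ is the Dirichlet $L$-function. Let $\Delta$ consist of the even and the imprimitive characters. It is a finite union of character groups of quotients of $G_{\overline{k}}$, hence closed. For $\chi\notin\Delta$, the character sheaf on $Z$ is ramified at each missing point of the projective line, with conductor $\fm\cdot\infty$. So its cohomology with and without supports agree, are concentrated in degree one, and have dimension $d-1$. By Theorem \ref{THM_Z}(1), the sheaf $M$ is $\Delta$-unramified.

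The set $\Delta\cap\widehat\Gamma$ is Galois stable and has $O_d(q^{d-1})$ elements. Condition \eqref{hyp} holds with $K=4+\kappa$. Apply Lemma \ref{LEM_Kernel}, Theorem \ref{THM_Galois}, and Theorem \ref{THM_Indep} with $h=d$.
\end{proof}

If $\fm$ is irreducible, we can take $\kappa=0$. For large $q$, a character of order at least $q^{d-1/4}$ is then odd and primitive. Thus Corollary \ref{COR_Every} and Theorem \ref{THM_Dirichlet}(2) give the first two theorems of the introduction.

\subsection{Elliptic curves}

\begin{theorem}
Let $d\geq34+4\kappa$, and let $\fm$ of degree $d$ satisfy the exponent condition of Theorem \ref{THM_Dirichlet}. Let $A$ be a non-isotrivial elliptic curve over $k(t)$ with good reduction at $\fm$ and conductor of degree at most $b$. For all but $O_{b,d}(q^{d-1/9})$ characters $\chi$ modulo $\fm$, the Galois group of $L(A\otimes\chi,T)$ over $\BQ(\mu_N)$ is the alternating or the symmetric group on its roots.
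\end{theorem}
\begin{proof}
Let $\mathcal{F}$ be the middle extension of $H^1$ of $A$ to $Z$. The sheaf $M=\mathcal{F}[1]$ is geometrically irreducible of weight $w=2$, with integral local factors. Let $\Delta$ consist of the imprimitive characters and of those for which $\chi^{12}$ is even. This set is closed and Galois stable, and it contains $O_d(q^{d-1})$ characters of $\Gamma$.

A tame character of inertia at $\infty$ which occurs in $\mathcal{F}$ has order dividing $12$. So for $\chi\notin\Delta$ the twist of $\mathcal{F}$ has no inertia invariants at the missing points. By the Grothendieck--Ogg--Shafarevich formula, its cohomology has a constant dimension $r\geq2d-2$. We conclude as before, with $K=8+\kappa$.
\end{proof}

\subsection{Class group characters}

\begin{theorem}
Let $C$ be a smooth projective geometrically connected curve over $k$, of genus $g$ and geometric gonality at least $19$. Let $J$ be its Jacobian, and embed $C$ into $J$ by a divisor of degree one.
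\begin{enumerate}
\item If $q$ is large in terms of $g$, then for every character $\chi$ of $J(k)$ with $|\ker\chi|\leq q^{1/4}$, the Galois group of $L(\chi,T)$ over $\BQ(\chi)$ contains $A_{2g-2}$.
\item Fix $C$, and suppose no ratio $\lambda_i/\lambda_l$ with $i\neq l$ of its Frobenius eigenvalues $\lambda_1,\ldots,\lambda_{2g}$ is a root of unity. Then this conclusion holds for a proportion $1-o(1)$ of the characters of $J(k_n)$ as $n\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The gonality condition says that $C$ is $18$-Sidon, and it implies $g\geq18$. The sheaf $\overline{\BQ}_\ell[1]$ on $C$ is unramified outside the trivial character, with $r=2g-2\geq34$. The embedding of $J$ by three times a theta divisor bounds the complexity in terms of $g$. Apply Corollary \ref{COR_Every} with $\kappa=0$ and $K=4$.

(2) Let $N_n$ be the exponent of $J(k_n)$. For any prime $\pi$, the $\pi$-part of $J(k_n)$ is the cokernel of $\Fr^n-1$ on the \'etale $\pi$-adic Tate module. By the Smith normal form, the $\pi$-part of $|J(k_n)|/N_n$ divides the adjugate of this matrix, and hence each eigenvalue of the adjugate. So at each finite place $v$ of $\BQ(\lambda_1,\ldots,\lambda_{2g})$, with $v_i=v(\lambda_i^n-1)$,
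\[
v\big(|J(k_n)|/N_n\big)\leq\sum_iv_i-\max_iv_i\leq\sum_{i<l}\min(v_i,v_l).
\]
The $\lambda_i$ have the same absolute value $q^{1/2}$, so our assumption makes them pairwise multiplicatively independent. By the theorem of Corvaja and Zannier \cite{CZ}, the ideals $(\lambda_i^n-1,\lambda_l^n-1)$ then have norm $\exp(o(n))$. Hence $|J(k_n)|/N_n=\exp(o(n))$, and Lemma \ref{LEM_Kernel} applies.
\end{proof}

\section{Appendix}

\subsection{Small cyclotomic integers} The following is a weak form of Loxton's theorem \cite{Lox}, proved with the identities of Cassels \cite{Cas}. We write $\omega(N)$ for the number of prime factors of $N$.

\begin{lemma}\label{LEM_Loxton}
Let $\beta\in E_N$ be an algebraic integer whose conjugates over $\BQ$ have absolute value at most $B$. Then
\[
\sum_{\zeta\in\mu_N}|\Tr_{E_N/E}(\beta\zeta)|\ll_E4^{\omega(N)}\varphi(N)B^2.
\]
\end{lemma}
\begin{proof}
For $b\in\BZ[\mu_N]$, let $\langle b\rangle$ be the mean of $|\sigma b|^2$ over the embeddings $\sigma$. We show by induction on $N$ that $b$ is a sum of at most $2^{\omega(N)}\langle b\rangle$ elements of $\pm\mu_N$. For $N=1$ this is the inequality $|b|\leq b^2$. Let $\pi$ be a prime factor of $N$.

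If $\pi^2\mid N$, write $b=\sum_{0\leq i<\pi}b_i\zeta_N^i$ with $b_i\in\BZ[\mu_{N/\pi}]$. Then $\langle b\rangle=\sum\langle b_i\rangle$, and we apply the induction hypothesis to each $b_i$.

Otherwise write $b=\sum_{0\leq i<\pi}b_i\zeta_\pi^i$ with $b_i\in\BZ[\mu_{N/\pi}]$. Then $(\pi-1)\langle b\rangle=\sum_{i<l}\langle b_i-b_l\rangle$. So some $l$ satisfies $\sum_i\langle b_i-b_l\rangle\leq2\langle b\rangle$. We apply the induction hypothesis to the coefficients in $b=\sum_i(b_i-b_l)\zeta_\pi^i$.

The formula for Ramanujan sums gives $\sum_\zeta|\Tr_{\BQ(\mu_N)/\BQ}(\zeta)|=2^{\omega(N)}\varphi(N)$. This proves the lemma for $E=\BQ$. In general, let $(y_i)$ be an integral basis of $E$, with dual basis $(y_i^*)$ for the trace form. Then
\[
\Tr_{E_N/E}(\beta\zeta)=\sum_iy_i^*\,\Tr_{\BQ(\mu_N)/\BQ}(b_i\zeta),\qquad b_i=\Tr_{E_N/\BQ(\mu_N)}(y_i\beta),
\]
and the conjugates of the integers $b_i$ are $O_E(B)$.
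\end{proof}

\subsection{Endomorphisms of a representation}

\begin{lemma}\label{LEM_End}
Let $V$ be an irreducible representation of $\mathrm{PGL}_r$ of size at least $s$, where $0\leq s\leq r$. Then $V\otimes V^\vee$ has a constituent of size $2s$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the highest weight of $V$, and let $b\in\BZ$ be a median of its entries. We have
\[
\sum_{i<r}(\lambda_i-\lambda_{i+1})\min(i,r-i)=\sum_i|\lambda_i-b|\geq s.
\]
Indeed, the middle sum is the size of $V$ if $b=0$, and it is at least $r|b|$ otherwise. Up to a power of the determinant, $V$ is the Cartan product of exterior powers $\Lambda^{i_1},\ldots,\Lambda^{i_l}$, where $\Lambda^i$ is taken $\lambda_i-\lambda_{i+1}$ times. By the inequality, we can choose integers $0\leq s_a\leq\min(i_a,r-i_a)$ with sum $s$.

Let $\theta_n=(1^n,0^{r-2n},(-1)^n)$. The representation $\mathrm{End}(\Lambda^{i_a})$ has a constituent of highest weight $\theta_{s_a}$. The triples of highest weights whose tensor product has an invariant vector are closed under addition, as one sees by multiplying invariant sections on a product of three flag varieties. Hence $\mathrm{End}(V)$ has a constituent of highest weight $\sum_a\theta_{s_a}$. Its size is $2s$.
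\end{proof}

\begin{thebibliography}{Chav}

\bibitem[BV]{BV} E. Breuillard and P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019).

\bibitem[Cam]{Cam} P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. 13 (1981).

\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{On a conjecture of R. M. Robinson about sums of roots of unity}, J. Reine Angew. Math. 238 (1969).

\bibitem[Cha]{Cha} B. Cha, \emph{Chebyshev's bias in function fields}, Compos. Math. 144 (2008).

\bibitem[CFJ]{CFJ} B. Cha, D. Fiorilli, and F. Jouve, \emph{Independence of the zeros of elliptic curve $L$-functions over function fields}, Int. Math. Res. Not. (2017), arXiv:1502.05294.

\bibitem[Chav]{Chav} N. Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. 87 (1997).

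\bibitem[CZ]{CZ} P. Corvaja and U. Zannier, \emph{A lower bound for the height of a rational function at $S$-unit points}, Monatsh. Math. 144 (2005).

\bibitem[DE]{DE} P. Diaconis and S. N. Evans, \emph{Linear functionals of eigenvalues of random matrices}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[DZ]{DZ} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007).

\bibitem[FFK]{FFK} A. Forey, J. Fres\'an, and E. Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[GT]{GT} R. Guralnick and P. H. Tiep, \emph{Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).

\bibitem[Jou]{Jou} F. Jouve, \emph{Maximal Galois group of $L$-functions of elliptic curves}, Int. Math. Res. Not. (2009), arXiv:0903.3898.

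\bibitem[Kan]{Kan} W. M. Kantor, \emph{$k$-homogeneous groups}, Math. Z. 124 (1972).

\bibitem[Ka1]{Ka1} N. M. Katz, \emph{Convolution and equidistribution}, Annals of Mathematics Studies 180, Princeton, 2012.

\bibitem[Ka2]{Ka2} N. M. Katz, \emph{On a question of Keating and Rudnick about primitive Dirichlet characters with squarefree conductor}, Int. Math. Res. Not. (2013).

\bibitem[KV]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem[Ko1]{Ko1} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. 601 (2006).

\bibitem[Ko2]{Ko2} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of algebraic curves, II: independence of the zeros}, Int. Math. Res. Not. (2008), arXiv:0807.2118.

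\bibitem[Lox]{Lox} J. H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972).

\bibitem[PG]{PG} C. Perret-Gentil, \emph{Roots of $L$-functions of characters over function fields, generic linear independence and biases}, Algebra Number Theory 14 (2020), arXiv:1903.05491.

\bibitem[QST]{QST} W. Sawin, with A. Forey, J. Fres\'an, and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023), arXiv:2101.00635.

\bibitem[Rib]{Rib} K. A. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem[SZ]{SZ} F. Stan and A. Zaharescu, with an appendix by K. S. Kedlaya, \emph{Weil numbers in finite extensions of $\BQ^{ab}$: the Loxton--Kedlaya phenomenon}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[Z]{Z} B. Zurbuchen, \emph{Equidistribution for Tannakian monodromy groups}, arXiv:2602.21878, version of February 2026.

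\end{thebibliography}

\end{document}
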